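\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title[Solitary waves with weak surface tension]{Nonexistence of supercritical solitary waves of finite amplitude with weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
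  We prove that no smooth two-dimensional irrotational solitary gravity wave survives the addition of surface tension. More precisely, given $\delta>0$, for all sufficiently small positive Bond numbers there is no solitary wave with Froude number $F\ge1$ whose height is at most $1-\delta$ times the stagnation height. Nothing is assumed about symmetry, sign, the number of crests or the rate of decay. The question goes back to the early 1980s, and the published nonexistence theorem concerns small waves with Bond number close to $1/3$. As a corollary, in the same range of heights there are no solitary waves of elevation at any speed. The proof uses the flow force to show that a wave would have a single crest, and then continues the wave analytically to a complex singularity above this crest.
\end{abstract}
\maketitle

\section{Introduction}

A solitary gravity wave with speed $c$ on water of depth $d$ outruns every linear wave: its Froude number $F=c/\sqrt{gd}$ exceeds $1$. This was proved in full generality by Kozlov, Lokharu and Wheeler~\cite{KLW}. Real water has surface tension, however, and then a linear wave with wavenumber $k/d$ has
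\begin{equation}\label{e:linear}
  F^2=(1+Bk^2)\frac{\tanh k}{k},\qquad B=\frac{\sigma}{gd^2}.
\end{equation}
Here $\sigma$ is the coefficient of surface tension divided by the density, and $B$ is the \emph{Bond number}. However small $B>0$ may be, every supercritical speed is now shared by a short capillary ripple. It is an old question whether the classical solitary wave survives this resonance. One expects that it does not, but the obstruction is exponentially small in $B$. In this paper we confirm the expectation for all amplitudes up to any fixed fraction of the largest possible one.

\subsection{Historical discussion}

For $B=0$, Amick and Toland~\cite{AT} constructed a continuum of solitary waves joining the uniform stream to the wave of extreme form. The solitary waves known for $B>0$ are of a different kind. They are subcritical, and include waves of depression for $B>1/3$~\cite{AK} and wave packets for $B<1/3$~\cite{IK90}.

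For $F>1$ and $0<B<1/3$, the profiles computed by Hunter and Vanden-Broeck~\cite{HV} in 1983 carry ripples which do not decay. Such generalized solitary waves were constructed by Beale~\cite{Beale}, Sun~\cite{Sun91} and Iooss and Kirchg\"assner~\cite{IK92}, and their ripples can be made exponentially small~\cite{SS,Lombardi}. Whether the ripples can vanish is a harder question. For the fifth-order KdV model it was answered negatively by Amick and McLeod~\cite{AM}. For the full equations, Sun~\cite{Sun99} proved in 1999 that there are no small solitary waves of KdV type when $B$ is slightly below $1/3$. Champneys, Vanden-Broeck and Lord~\cite{CVL} gave numerical evidence that nonexistence extends further. The limit $B\to0$ is the relevant one for a channel of water, since a depth of ten centimetres already gives $B<10^{-3}$. In this limit, the ripples on steep periodic waves have been studied by formal methods, from Longuet-Higgins~\cite{LH} to Shelton and Trinh~\cite{ST}; see also~\cite{CV}.

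The nonexistence theorems which allow for large amplitudes concern a single restoring force. Besides~\cite{KLW}, they cover deep water~\cite{Hur,IT}, pure capillary waves~\cite{IPTT} and, very recently, fully localized gravity waves in three dimensions~\cite{LN}. They rest on integral identities or on the maximum principle, and do not have to detect an exponentially small quantity.

\subsection{Statement of the main result}

In a frame moving with the wave, an irrotational flow in the region $0<Y<d+\eta(X)$ has a stream function $\psi$ satisfying
\begin{equation}\label{e:physical}
  \begin{alignedat}{2}
    \Delta\psi&=0&\qquad&\text{for }0<Y<d+\eta,\\
    \psi&=0&&\text{on }Y=0,\\
    \psi&=cd&&\text{on }Y=d+\eta,\\
    \tfrac12|\nabla\psi|^2+g\eta-\frac{\sigma\eta_{XX}}{(1+\eta_X^2)^{3/2}}&=\tfrac12c^2&&\text{on }Y=d+\eta.
  \end{alignedat}
\end{equation}
A \emph{solitary wave} is a solution with $\eta\not\equiv0$, of class $C^2$ up to the boundary, such that
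\begin{equation}\label{e:asym}
  \eta\to0,\qquad\nabla\psi\to(0,c)\qquad\text{uniformly as }X\to\pm\infty.
\end{equation}
Evaluating the last condition in \eqref{e:physical} at a highest point shows that $\sup\eta\le c^2/2g$. When $\sigma=0$, the ratio of the two sides takes every value in $(0,1)$ along the continuum in~\cite{AT}. Our main result is that this changes abruptly when $\sigma>0$.

\begin{theorem}\label{t:informal}
  For every $\delta\in(0,1)$ there exists $B_0>0$ such that, if $0<B<B_0$, there is no solitary wave with $F\ge1$ and
  \begin{equation}\label{e:height}
    \sup\eta\le(1-\delta)\frac{c^2}{2g}.
  \end{equation}
\end{theorem}

See Theorem~\ref{t:main} for a slightly stronger version. In particular, no smooth solitary gravity wave is a limit, with convergence of speeds and uniform convergence of profiles, of solitary waves with $\sigma>0$. No lower bound on the amplitude or on $F-1$ is imposed, so one threshold $B_0$ serves for large and for arbitrarily small waves. For waves of elevation the hypothesis on the speed can be dropped.

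\begin{corollary}\label{c:informal}
  If $0<B<B_0$, there is no solitary wave with $0\le\eta\le(1-\delta)c^2/2g$.
\end{corollary}

Some hypothesis on the speed or the sign is necessary, because of the slow wave packets in~\cite{IK90}. Our proof is by compactness and gives no numerical value for $B_0$. It leaves open whether there are isolated families of waves whose crests approach stagnation as $B\to0$, and it does not treat Bond numbers which are not small.

\subsection{Strategy of the proof}

Suppose that there is a sequence of waves with $B\to0$. A priori these could have any number of crests, and could be covered by steep ripples of wavelength $O(B)$ resembling Crapper's waves~\cite{Crapper}. We control both features with the flow force flux function of~\cite{KLW}. With surface tension this function need not be positive, but certain weighted averages of it are. These averages bound the energy of the ripples, and they prevent the wave from forming a second crest.

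Next we regard the dynamic boundary condition as an ordinary differential equation in the complex plane, following Lewy~\cite{Lewy}, and integrate it inwards from both ends of the channel. This continues the waves beyond their free surfaces. They converge there either to a solitary gravity wave or, if the amplitude tends to zero, to a complex solution with $F=1$ which is seen far above the crest. A nodal argument shows that in both cases the first singularity of the limit is a single square-root branch point. Near this point the problem reduces to a first-order equation without parameters. The absence of ripples at both ends would force the formal series solution of that equation to converge, whereas its coefficients grow factorially.

Detecting exponentially small terms near a complex singularity is the method of Kruskal and Segur~\cite{KS}. It was made rigorous for other free boundary problems in, for instance,~\cite{TX}, and the balance near the branch point appears in the formal analysis of~\cite{ST}. For the singularities of periodic waves on deep water, see Grant~\cite{Grant} and Plotnikov and Toland~\cite{PT}.

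Section~\ref{s:prelim} reformulates the problem in conformal variables and deduces Corollary~\ref{c:informal}. The theorem is proved in Section~\ref{s:proof}.

\section{Statement of the problem}\label{s:prelim}

\subsection{Notation}

Let $S_T=\{\zeta=x+i\psi:|\psi|<T\}$. For a holomorphic function $f$ and $s=x+it$ we write
\[
  f_\pm(s)=f(s\pm i),\qquad \av f(s)=\frac12\int_{-1}^1f(s+i\psi)\,d\psi .
\]
Convolutions are taken in $x$. If $f$ and its derivatives are bounded in a closed strip of width $2$, the Poisson formula gives
\begin{equation}\label{e:poisson}
  f_\pm=\CC\av f\pm i\av f',\qquad f=P*\av f,\qquad P(\zeta)=\tfrac\pi4\sech^2(\pi\zeta/2),
\end{equation}
where $\CC$ is the Fourier multiplier $k\coth k$. Equivalently,
\begin{equation}\label{e:kernel}
  \CC f(x)=f(x)+\operatorname{p.v.}\!\int K(x-x')\big(f(x)-f(x')\big)\,dx',\qquad K(x)=\frac{\pi}{4\sinh^2(\pi x/2)}.
\end{equation}

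For $0<\gamma<\pi$ we define weighted averages $[f]=\varphi*f$, where
\begin{equation}\label{e:weight}
  \varphi(x)=\frac\gamma4\sech^2\frac{\gamma x}2,\qquad \av\varphi(x)=\frac{\sin\gamma}{2(\cosh\gamma x+\cos\gamma)}>0.
\end{equation}
We have $\int\varphi=1$ and $|\varphi'|\le\gamma\varphi$, so that convolution with a kernel which is $O(e^{-\pi|x|})$ is bounded on $L^2(\varphi\,dx)$. Since $\CC f-f$ is a singular integral of $f'$ whose kernel decays at this rate, $[(\CC f)^2]\le C[f^2+f'^2]$. Also $|\CC\varphi-\varphi|\le C\gamma^2\varphi$. These constants are uniform for $\gamma$ bounded away from $\pi$.

\subsection{Reformulation}

Choose units with $c=d=1$, and put $\alpha=F^{-2}$ and $\beta=BF^{-2}$. The Hopf lemma and the maximum principle give $\psi_Y>0$. The inverse $z(\zeta)=X+iY$ of the complex potential extends by reflection to $S_1$. The function $\omega=\log z'$ is holomorphic in $S_1$ and $C^1$ up to the boundary, and
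\begin{equation}\label{e:class}
  \omega\text{ is real on }\R,\qquad|\im\omega|<\pi/2,\qquad\omega\to0\ \text{ as }|x|\to\infty.
\end{equation}
Set $u=z'-1$ and
\[
  \rho=\frac{\omega_++\omega_-}2,\quad\theta=\frac{\omega_+-\omega_-}{2i},\quad q=e^{-\rho},\quad\eta=\av u,\quad Q=1-2\alpha\eta.
\]
For real $s$, the functions $\theta$, $q$ and $\eta$ are the inclination of the surface, the fluid speed on it, and its elevation. The dynamic condition becomes
\begin{equation}\label{e:bern}
  2\beta q\theta'=q^2-Q,
\end{equation}
and \eqref{e:height} says that $Q\ge\delta$ on $\R$. By \eqref{e:bern} and Privalov's theorem, all derivatives of $\omega$ are bounded in $\overline{S_1}$.

In terms of $b=z'_-$ and $r=e^{-i\theta}=bq$, we have $z'_+=b/r^2$ and
\begin{equation}\label{e:ode}
  2i\beta r'=\frac{r^2}b-Qb,\qquad Q'=i\alpha b\,(r^{-2}-1).
\end{equation}
If $\omega$ is holomorphic in $S_T$, then $(r,Q)$ is known for $|t|<T-1$, but the coefficient $b$ is known up to $t=T+1$. Solving \eqref{e:ode} therefore continues $\omega$ upwards, through $\omega_+=\omega_--2\log r$, and by reflection also downwards. We often use $y=q^2/Q-1$ in place of $r$. Then
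\begin{equation}\label{e:y}
  y'=\frac{q}{i\beta}\,y-(1+y)\Big(\frac{2b'}b+\frac{Q'}Q\Big),\qquad Q'=i\alpha\Big(\frac1{bQ(1+y)}-b\Big).
\end{equation}
Thus $y$ is strongly damped along paths on which $\im(q\,ds)<0$. For $\beta=0$ the equations are
\begin{equation}\label{e:gravity}
  Qz'_+z'_-=1,\qquad Q'=i\alpha\Big(\frac1{bQ}-b\Big).
\end{equation}

In these variables, the surface value of the flow force flux function of~\cite{KLW} is
\[
  \Phi=\av{z'+1/z'-2}=\av{u^2/(1+u)}.
\]
The first equation in \eqref{e:ode} reads $1/z'_+=Qz'_-+2i\beta r'$. Taking its imaginary and real parts on $\R$ and using \eqref{e:poisson}, we obtain
\begin{gather}
  \Phi=\alpha\eta^2-2\beta J,\qquad J=1-\cos\theta,\label{e:flow}\\
  (\CC-\alpha)\eta+\beta(\sin\theta)'=\alpha\eta\,\CC\eta+\tfrac12\CC\Phi.\label{e:babenko}
\end{gather}
The second identity is Babenko's equation~\cite{Babenko} with surface tension. By \eqref{e:kernel},
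\begin{equation}\label{e:D}
  \eta\,\CC\eta=\tfrac12\CC(\eta^2)+\tfrac12\eta^2+\DD,\qquad\DD(x)=\frac12\int K(x-x')\big(\eta(x)-\eta(x')\big)^2dx',
\end{equation}
so it can be written as
\begin{equation}\label{e:N}
  (\CC-\alpha+\beta\partial_x^2)\eta=\NN:=\alpha(\DD+\tfrac12\eta^2)+\CC(\alpha\eta^2-\beta J)+\beta(\eta'-\sin\theta)'.
\end{equation}
Since $\eta'=|z'_+|\sin\theta$ and $|z'_+-1|\le|\CC\eta|+|\eta'|$, we have
\begin{equation}\label{e:slope}
  \eta'^2\le CJ,\qquad[\,|\eta'-\sin\theta|\,]\le C[\eta^2+J],
\end{equation}
with $C$ depending on $\sup|z'|$. Finally, Cauchy's theorem moves the average of $\Phi$ to the bed, where $u$ is real and $1+u>0$:
\begin{equation}\label{e:positive}
  \alpha[\eta^2]-2\beta[J]=\av\varphi*\frac{u^2}{1+u}\ge0.
\end{equation}

\subsection{Dispersion relation}

Let $0\le\alpha\le1$. The operator $f\mapsto(\CC-\alpha+\beta\partial_x^2)\av f$ has symbol
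\[
  \Lambda(k)=\cosh k-(\alpha+\beta k^2)\frac{\sinh k}k.
\]
When $\beta=0$, the zeros have $k^2$ real by Sturm--Liouville theory. Those with $|\im k|\le\pi$ are $\pm i\tau$, where $\tau\cot\tau=\alpha$ and $0\le\tau\le\pi/2$. For large $\re k$ we have $\Lambda/\sinh k=1-\beta k-\alpha/k+O(e^{-2\re k})$. By Rouch\'e's theorem, for small $\beta>0$ there are exactly four zeros with $|\im k|\le\pi$: a nearby pair $\pm i\tau$ with $\tau\ge0$, and a real pair $\pm k_0$ with $\beta k_0\to1$ as $\beta\to0$. Moreover,
\[
  \widehat G(k)=\frac{(k^2+\tau^2)(1-k^2/k_0^2)}{\Lambda(k)}
\]
is even and holomorphic for $|\im k|\le\pi$, is positive on the imaginary axis there, and is bounded by $C(1+|k|)^3e^{-|\re k|}$ uniformly in $\alpha$ and $\beta$. So the kernel $G$ and each of its derivatives are uniformly $O(e^{-\pi|x|})$ in $S_T$ for any $T<1$. By construction,
\begin{equation}\label{e:reduce}
  (\CC-\alpha+\beta\partial_x^2)\av f=N\quad\Longrightarrow\quad(\tau^2-\partial_x^2)(f+k_0^{-2}f'')=G*N.
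\end{equation}
This also holds for $\beta=0$, with $k_0=\infty$. As $(\alpha,\beta)\to(1,0)$ we have $1-\alpha=(\frac13+o(1))\tau^2$ and $\widehat G(0)\to3$.

\subsection{Precise statement of the main result}

Since $\beta\le B$ when $F\ge1$, the following implies Theorem~\ref{t:informal}.

\begin{theorem}\label{t:main}
  For every $\delta\in(0,1)$ there exists $\beta_0>0$ with the following property. If $0<\alpha\le1$, $0<\beta<\beta_0$, and $\omega$ solves \eqref{e:class}--\eqref{e:bern} with $Q\ge\delta$ on $\R$, then $\omega\equiv0$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{c:informal}]
  It suffices to show that a solitary wave with $\eta\ge0$ has $\alpha\le1$; compare~\cite{AK}. Average \eqref{e:N} and use \eqref{e:slope} and \eqref{e:positive}. For the given wave and $\gamma\to0$, this yields
  \[
    \big(1-\alpha+O(\gamma^2)\big)[\eta]\ge\big(\alpha-O(\gamma)\big)[\eta^2]>0.\qedhere
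  \]
\end{proof}

We will use one result about gravity waves. It is the irrotational case of \cite[Corollary~1.2]{KLW}, whose symmetry statement goes back to~\cite{CS}.

\begin{theorem}[\cite{KLW}]\label{t:KLW}
  Consider a solution of \eqref{e:physical} with $\sigma=0$ and $\eta\not\equiv0$ which is smooth with bounded derivatives, has $\inf\psi_Y>0$, and satisfies \eqref{e:asym} as $X\to+\infty$. Then it is a solitary wave with $F>1$. After a translation, $\eta$ is even and $\eta_X<0$ for $X>0$.
\end{theorem}

\section{Proof of the main result}\label{s:proof}

Suppose that Theorem~\ref{t:main} fails for some $\delta$. Then there is a sequence of nontrivial solutions with $Q_n\ge\delta$, $\beta_n\to0$ and $\alpha_n\to\alpha_*\in[0,1]$. Let $\tau_*=\lim\tau_n$. We usually omit the index $n$, assume that it is large, and pass to subsequences without comment. Constants $C$ are independent of $n$, and $o(1)$ refers to $n\to\infty$.

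\subsection{Uniform bounds}

\begin{lemma}\label{l:bound}
  We have $|\omega|\le C$ in $\overline{S_1}$.
\end{lemma}
\begin{proof}
  Suppose that $M=\sup|\re\omega|\to\infty$. After a translation, $\log q(0)=\pm M$. Define $f(\zeta)=\mp\omega(i+\beta e^{-M}\zeta)-M$ for $-e^M/\beta\le\im\zeta\le0$. Then $-2M\le\re f\le0$, $\re f(0)=0$ and $|\im f|\le\pi/2$. Since $\eta>-1$, we have $\delta\le Q\le3$, and \eqref{e:bern} gives
  \[
    -(\im f)'=a_1e^{\re f}-a_2e^{-2M-\re f}\quad\text{on }\R,\qquad\delta/2\le a_1,a_2\le3/2.
  \]
  The right-hand side is bounded. By Privalov's theorem, $f$ converges locally uniformly in the closed lower half-plane. For the limit, $h=-(\im f)'$ is bounded, $h\ge\frac\delta2e^{\re f}$, and $\int h\le\pi$. Hence, for $|x|\ge1$,
  \[
    \re f(x)=-\frac1\pi\int\log\frac{|x-x'|}{|x'|}\,h(x')\,dx'\ge-\log|x|-C.
  \]
  But then $h$ is not integrable.
\end{proof}

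By a \emph{limit flow} we mean a locally uniform limit in $S_1$ of real translates $\omega_n(\,\cdot+x_n)$.

\begin{lemma}\label{l:limit}
  Every limit flow is bounded and holomorphic in a strip wider than $S_1$, satisfies \eqref{e:gravity}--\eqref{e:N} with $(\alpha,\beta)=(\alpha_*,0)$, and has $\sup_\R|\theta|<\pi/2$. If $\alpha_*\in\{0,1\}$, every limit flow vanishes.
\end{lemma}
\begin{proof}
  The boundary values of $z'$ and $1/z'$ converge weak-$*$, while $Q$ and $\Phi$ converge locally uniformly and $\beta r'\to0$ in distributions. So the limit satisfies $\Phi=\alpha_*\eta^2$, and \eqref{e:gravity} holds almost everywhere on $\R$. As $b^{\pm1}$ are bounded and holomorphic for $0<t<2$, Picard iteration continues $Q$ to half-discs of a fixed radius. Then $1/(bQ)$ continues $z'_+$ across $\R$, as in~\cite{Lewy}. The remaining identities follow as before.

  If $\alpha_*=0$, then $q\equiv1$ and $\omega\equiv0$. Otherwise, the pressure $\frac12(1-|z'|^{-2})+\alpha_*(1-|\im z|)$ is bounded, superharmonic and nonconstant in $S_1$, and vanishes on the boundary. The Hopf lemma gives $q^2\theta'+\alpha_*q^{-1}\cos\theta>0$. Since $|\theta|\le\pi/2$, the value $\pi/2$ cannot be attained by $|\theta|$. The same applies to limits of translates, and so $\sup|\theta|<\pi/2$.

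  If $\alpha_*=1$, averaging \eqref{e:N} with small $\gamma$ gives $[\eta^2]\le C\gamma^2[\,|\eta|\,]$, whence $[\eta^2]\le C\gamma^4$. Dividing by $\gamma$ and letting $\gamma\to0$, we find $\eta\equiv0$.
\end{proof}

From now on we fix $\gamma\in(2,\pi)$, with $\gamma>2\tau_*$ if $\alpha_*>0$. On $\R$ let $v=u+k_0^{-2}u''$, so that
\begin{equation}\label{e:v}
  \tau^2v-v''=G*\NN.
\end{equation}
The next lemma shows that this smooth function controls the surface, including any ripples.

\begin{lemma}\label{l:energy}
  Let $|a|\le1/4$, $\xi=\eta-a$ and $\tilde a=\frac32\alpha a^2-(1-\alpha)a$. Then
  \begin{equation}\label{e:energy}
    [\DD]\le C\big([\xi^2]+\beta[J]+\tilde a^2\big),\qquad[\xi^2]\le\beta[J]+C\big([(v-a)^2]+\tilde a^2\big).
  \end{equation}
  Consequently,
  \begin{equation}\label{e:closed}
    [\eta^2+\beta J+\DD]+|\tau^2v-v''|\le C[v^2].
  \end{equation}
\end{lemma}
\begin{proof}
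  Equation \eqref{e:babenko} can be written as
  \[
    (1-2\alpha a)\CC\xi=\alpha(1+a+\CC\xi)\xi+\CC(\tfrac\alpha2\xi^2-\beta J)-\beta(\sin\theta)'+\tilde a.
  \]
  By Lemma~\ref{l:bound}, $\xi$, $\xi'$ and $\CC\xi$ are bounded, and so \eqref{e:kernel} gives $|\CC(\varphi\xi)|\le C\varphi$, for $\varphi$ or any translate of it. Testing with $\varphi\xi$, and using \eqref{e:slope} and \eqref{e:D} with $\xi$ in place of $\eta$, we obtain the first inequality in \eqref{e:energy}.

  Let $j_\eps$ be a Gaussian of unit mass and width $\eps\le1$. Since $j_\eps\le C\eps K$,
  \begin{equation}\label{e:mollify}
    |\xi-j_\eps*\xi|^2\le C\eps\DD,\qquad j_\eps*\xi=\av{j_\eps}*(u-a),\qquad v-u=k_0^{-2}P''*\xi.
  \end{equation}
  Hence $[\xi^2]\le C\eps[\DD]+C_\eps[(v-a)^2]+C_\eps\beta^4[\xi^2]$. Fixing $\eps$ small gives the second inequality. Now take $a=0$. By \eqref{e:positive}, $\beta[J]\le\frac12[\eta^2]$, so the first term in \eqref{e:closed} is bounded as claimed. For the second, use \eqref{e:v}, \eqref{e:slope} and $|G|+|G'|+|\CC G|\le C\varphi$.
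\end{proof}

\subsection{Reduction to a single crest}

\begin{proposition}\label{p:crest}
  We have $\alpha_*>0$ and $\tau>0$. After translations, for each $T<1$,
  \begin{equation}\label{e:decay}
    |\omega|+\tau^{-1}|\omega'|\le C\tau^2e^{-\tau|x|}\quad\text{in }S_T,
  \end{equation}
  and one of the following holds.
  \begin{enumerate}
    \item[(I)] $\alpha_*<1$, and $\omega$ converges in $S_1$ to an even solitary gravity wave $\omega_*$, with $\im\omega_*<0$ for $x>0$ and $0<\psi\le1$.
    \item[(II)] $\alpha_*=1$, $\tau\to0$, $\omega'(0)=0$, and $\tau^{-2}\omega(x/\tau)\to\frac13\sech^2(x/2)$ uniformly on $\R$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  By \eqref{e:closed}, $v\not\equiv0$ and $\tau^2\le C\sup|v|$. Together with Lemma~\ref{l:limit}, this excludes $\alpha_*=0$.

  \emph{The case $\alpha_*<1$.} For a small fixed $\eps>0$, the set $E=\{|v|\ge\eps\}$ is compact and nonempty. By \eqref{e:closed},
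  \[
    |v|\le Ce^{-\tau|\cdot|}*v^2\le Ce^{-\tau|\cdot|}*(\eps|v|+\mathbf 1_E).
  \]
  Iterating the outer inequality gives decay at rate $3\tau/4$ away from $E$. The first inequality then improves this to
  \begin{equation}\label{e:dist}
    |v|\le Ce^{-\tau\dist(x,E)},\qquad|G*\NN|\le Ce^{-2\tau\dist(x,E)}.
  \end{equation}
  The limit flow centred at $\max E$ is nontrivial and decays at $+\infty$. By Theorem~\ref{t:KLW} it is a solitary wave.

  Suppose that the diameter of $E$ is unbounded. Then $\R\setminus E$ has a bounded component of length $2\ell\to\infty$, which we translate to $(-\ell,\ell)$. The limit flows centred at $\pm\ell$ each decay in one direction, and so are also solitary waves. Inverting $\tau^2-\partial_x^2$ in \eqref{e:v} and using \eqref{e:dist}, we find by dominated convergence that
  \[
    e^{\tau\ell}v\to\bar v=c_+e^{\tau_*x}+c_-e^{-\tau_*x}\quad\text{in }L^2(\varphi\,dx).
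  \]
  The coefficients are computed from the limit flows at $\pm\ell$. As $\CC e^{\mp\tau_*x}=\alpha_*e^{\mp\tau_*x}$,
  \[
    c_\pm=\frac1{2\tau_*}\int e^{\mp\tau_*x}\,G*\NN\,dx=\frac{\alpha_*\widehat G(i\tau_*)}{2\tau_*}\int e^{\mp\tau_*x}\big(\DD+(\tfrac12+\alpha_*)\eta^2\big)\,dx>0.
  \]
  By \eqref{e:closed} and \eqref{e:mollify}, also $e^{\tau\ell}u\to\bar v$ and $e^{\tau\ell}\eta\to\av{\bar v}$ in $L^2(\varphi\,dx)$. Since $J\ge0$, the identity in \eqref{e:positive} yields $[\av{\bar v^2}-\alpha_*\av{\bar v}^2](0)\le0$. But a direct calculation gives
  \[
    \av{\bar v^2}-\alpha_*\av{\bar v}^2=2c_+c_-\Big(1-\frac{\sin2\tau_*}{2\tau_*}\Big)>0.
  \]
  So $E$ has bounded diameter. Now \eqref{e:decay} follows from \eqref{e:dist}, \eqref{e:closed} and $u=P*\eta$. Statement (I) follows from Theorem~\ref{t:KLW} and the maximum principle.

  \emph{The case $\alpha_*=1$.} Here $\tau\to0$, and $\sup|v|\to0$ by Lemma~\ref{l:limit}. Put
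  \[
    m(x)=\sup_{x'}e^{-|x-x'|/2}|v(x')|>0,\qquad\nu=\tau^2m+m^2.
  \]
  Then $m(x+x')\le e^{|x'|/2}m(x)$ and $u^2\le C[v^2]\le Cm^2$. Thus $|v''|\le C\nu=o(m)$, and Taylor's formula gives $m\le C(|v|+|v'|)$.

  Fix $x$ and apply Lemma~\ref{l:energy} with $a=v(x)$, evaluating all averages at $x$. Since $\gamma>2$, Taylor's formula also gives $[(v-a)^2]+\tilde a^2\le C(v'^2+\nu^2)$. Because $[\eta]=\av\varphi*u$, we have
  \[
    [\eta^2]-\av\varphi*u^2=[\xi^2]-\av\varphi*(u-a)^2\le[\xi^2].
  \]
  Inserting this and \eqref{e:energy} into \eqref{e:positive}, we obtain
  \begin{equation}\label{e:first}
    \beta[J]+(1-\alpha)[\eta^2]\le C(v'^2+\nu^2)+\av\varphi*\frac{u^3}{1+u}.
  \end{equation}
  The last term is $O(m^3)$.

  Consider any sequence of points $x=x_n$ at which $v'/v\to0$. There $m\le C|a|$, so \eqref{e:first} and \eqref{e:energy} show that $[\beta J+\xi^2+\DD]=o(a^2)$. Since $u-a=P*\xi$, it follows that $u(x+\cdot)/a\to1$ pointwise, and the last term in \eqref{e:first} is $(1+o(1))a^3$. From \eqref{e:N} and \eqref{e:slope} we also get $G*\NN=(\frac32\widehat G(0)+o(1))a^2$, that is,
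  \begin{equation}\label{e:kdv}
    v''=\tau^2v-(\tfrac92+o(1))v^2.
  \end{equation}
  At critical points of $v$ we have $v\ne0$, and \eqref{e:first} becomes $\frac13\tau^2v^2\le v^3+o(\tau^2v^2+|v|^3)$. Hence $v>0$ and $v\ge(\frac13-o(1))\tau^2$ there, and \eqref{e:kdv} gives $v''<0$. Therefore $v$ is positive and has exactly one critical point, which we place at $0$.

  On either side of $0$, regard $v'^2$ as a function of $v$. It vanishes at $v=0$, and its derivative is $2v''\le2\tau^2v+C(v^2+v'^2)$. By Gronwall's inequality, $v'^2\le C(\tau^2v^2+v^3)$. So $v'/v\to0$ uniformly, and \eqref{e:kdv} and $u/v\to1$ hold uniformly on $\R$. Integrating, $v'^2=\tau^2v^2-(3+o(1))v^3$. This forces $\tau>0$, and together with \eqref{e:kdv} it gives
  \[
    \tau^{-2}v(x/\tau)\to\tfrac13\sech^2(x/2),\qquad v\le C\tau^2e^{-\tau|x|},\qquad|v'|\le\tau v.
  \]
  Finally, \eqref{e:first} and \eqref{e:energy} now yield $[\xi^2]\le C\tau^2v^2$, and \eqref{e:decay} follows from $u'=P'*\xi$. A further translation by $o(1/\tau)$ puts the maximum of $\omega|_\R$ at $0$.
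\end{proof}

\subsection{Continuation across the free surface}

Estimates in the complex plane will be expressed using the weights
\[
  \lambda(\zeta)=\tau+\frac1{1+|x|+\big||\psi|-\pi/\tau\big|},\qquad w(\zeta)=\lambda^2e^{-\tau|x|/2}.
\]
They satisfy $w\le C(1+|x|)^{-2}$. Up to constants, $w\lambda^j$ and $w^2\lambda^j$ are preserved by bounded shifts of $\zeta$ and by convolution with $e^{-\pi|x|}$. On horizontal lines,
\begin{equation}\label{e:weights}
  \int_{|x|}^\infty w\lambda^{j+1}\le C_jw\lambda^j\quad(j\ge0),\qquad\int_{|x|}^\infty w\le C\lambda.
\end{equation}
The first bound holds because $w\lambda\le-C\partial_xw$ for $x>0$. In any fixed strip, $\lambda$ is comparable to $\tau$.

We diagonalize \eqref{e:ode} at the uniform stream. Let $k_1>k_2>0$ be the roots of $\beta k^2-k+\alpha=0$, so that $\beta k_1\to1$ and $k_2\to\alpha_*$. The variables
\[
  U_1=r-1-\frac{Q-1}{2\beta k_1},\qquad U_2=Q-1-2\beta k_2(r-1)
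\]
satisfy
\begin{equation}\label{e:diag}
  U_j'=-ik_j\big(U_j-f_j(U,b-1)\big),\qquad j=1,2.
\end{equation}
The $f_j$ are holomorphic and bounded near the origin, uniformly in $n$, and $f_j$ and $\partial_Uf_j$ vanish there.

For fixed $n$, $\omega$ decays exponentially in $\overline{S_1}$, by \eqref{e:closed} and interpolation with its bounded derivatives. On a half-strip far enough to the right in which $b-1$ decays exponentially, \eqref{e:diag} has a unique exponentially decaying solution. It is found by applying the contraction principle to
\[
  U_j(s)=-ik_j\int_0^\infty e^{ik_jx'}f_j(U,b-1)(s+x')\,dx'.
\]
This solution is holomorphic, and by uniqueness it agrees with the given one on the real axis. By induction, for every $T$ the function $\omega$ continues, with exponential decay, to the part of $S_T$ where $x$ is large, depending on $n$ and $T$. When we continue $(r,Q)$ \emph{from the right}, we start in this region. The reflection $\zeta\mapsto-\bar\zeta$ turns each statement below into one about continuation from the left.

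\begin{lemma}\label{l:tail}
  There is a constant $C_0$ with the following property. Suppose that $b$ continues to $\{x\ge x_0,\ t_1\le t\le t_2\}$, where $t_1>0$, and put $W(x)=\int_x^\infty\max_t|b'|\,dx'$. If $W(x_0)\le1/C_0$, then $(r,Q)$ continues from the right to
  \[
    x\ge x_0,\qquad t_1\le t\le t_2-C_0\int_{x_0}^\infty W\,dx,
  \]
  and $|\log r|+|Q-1|\le C_0W(x)$ there.
\end{lemma}
\begin{proof}
  We integrate leftwards along the curves $dt/dx=C_0W(x)$. The functions $V_j=U_j-f_j$ satisfy $U_j'=-ik_jV_j$. Put $|V|=|V_1|+|V_2|$. As long as $U$ is small, we have $|U|\le C(|V|+W)$, because $|b-1|\le W$, and
  \[
    \frac{d|V|}{dx}\ge\big(C_0W-C(|U|+W)\big)\big(k_1|V_1|+k_2|V_2|\big)-C_1|b'|.
  \]
  Here $C$ and $C_1$ do not depend on $C_0$. For fixed $n$, both $U$ and $W$ are integrable, so Gronwall's inequality gives $|V|\le2C_1W$ for large $x$. If $C_0$ is large, the first term on the right is nonnegative for as long as $|V|\le2C_1W$, and then integration gives $|V|\le C_1W$. Hence this bound persists to $x=x_0$.
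\end{proof}

Near $t=0$ we only know that $|b'|\le C/t$, and Lemma~\ref{l:tail} does not apply. This is the layer in which steep ripples could live. We exclude them by a second use of the flow force.

\begin{lemma}\label{l:layer}
  Fix a sufficiently small $t_0>0$ and any $\eps>0$. Suppose that $(r,Q)$ continues from the right along $\{x\ge-\eps,\ t=t_0\}$, with $|\log r|\le Cw$ and $y\to0$ uniformly there, and likewise from the left. Then $\omega$ continues to $S_{1+t_0}$, where $|\omega|\le Cw$.
\end{lemma}
\begin{proof}
  Let $x_0\ge-\eps$ be minimal such that $(r,Q)$ continues to $\{x>x_0,\ 0\le t\le t_0\}$ with $|y|\le1/4$. Integrating the equation for $Q$ in \eqref{e:y} upwards shows that $|Q(s)/Q(x)-1|\le1/4$ there if $t_0$ is small. Hence $r^{\pm1}$, $Q^{\pm1}$ and $1/\re q$ are bounded, and the solution continues a little beyond $x=x_0$. Integrating the equation for $y$ downwards gives
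  \begin{equation}\label{e:layer}
    |y|\le o(1)+C\int_t^{t_0}e^{-(t'-t)/C\beta}\,\frac{dt'}{t'}\le o(1)+\frac{C\beta}t.
  \end{equation}

  Suppose that $x_0>-\eps$. Then $|y|=1/4$ at some point $x_0+it$, and $t\le C\beta$ by \eqref{e:layer}. Take $\sqrt{Q(x_0)}\,(s-x_0)/\beta$ as a new variable, again called $s$, and replace $b$ by $\sqrt{Q(x_0)}\,b$. The rescaled $\theta$ is uniformly Lipschitz on $\R$, so $b$ is equicontinuous up to $\R$. In the limit, $b^{\pm1}$ are bounded and holomorphic in the upper half-plane, and
  \begin{equation}\label{e:capillary}
    |r|=1,\qquad2ir'=1/\bar b-b\qquad\text{on }\R.
  \end{equation}
  Moreover, $r^{\pm1}$ are bounded and holomorphic in the first quadrant, $r/b=1+O(1/t)$ there by \eqref{e:layer}, and $|r^2/b^2-1|=1/4$ at some point of the closed quadrant.

  As $1/\bar b$ extends boundedly to the lower half-plane, Cauchy's formula gives
  \begin{equation}\label{e:cauchy}
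    b'(s)=-\frac2\pi\int\frac{r(x')-1}{(x'-s)^3}\,dx'.
  \end{equation}
  Thus $b=b_\infty+O(1/t)$ for a constant $b_\infty$, and $r=b_\infty+O(1/t)$ in the quadrant. By reflection, $r$ is bounded and holomorphic in the right half-plane. Vitali's theorem, applied to its dilates, shows that $r(x)\to b_\infty$ as $x\to+\infty$. So $|b_\infty|=1$, and after multiplying $r$ and $b$ by $\bar b_\infty$ we may assume that $b_\infty=1$.

  The harmonic function $H(s)=\im\int_{i\infty}^s(b-1)^2b^{-1}\,ds$ is $O(1/(1+t))$. By \eqref{e:capillary}, it equals $|r-1|^2$ plus a constant on $\R$. Letting first $x\to+\infty$ and then $t\to\infty$ in the Poisson formula shows that the constant is zero. Hence
  \[
    \int|r-1|^2\,dx=\lim_{t\to\infty}\pi tH(it)<\infty.
  \]
  Now \eqref{e:cauchy} gives $b-1=O(t^{-3/2})$ and $H=O(t^{-2})$, so this integral vanishes. Then $r\equiv b\equiv1$, a contradiction.

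  Thus $x_0=-\eps$. The continuations from the right and from the left agree on $(-\eps,\eps)$, and so they fit together. The bound follows from the Phragm\'en--Lindel\"of principle applied to $\omega\cosh(\tau\zeta/2)$.
\end{proof}

\subsection{Long waves}

In this subsection we assume (II). The singularity is then at a height close to $\pi/\tau$, and we must continue the waves through an unbounded number of strips without losing control of the constants. Put $\kappa=\frac32\widehat G(0)=\frac92+o(1)$.

\begin{lemma}\label{l:gain}
  Suppose that $|\omega|\le Aw$ in $S_T$, and let $0<\eps<T-1$. Then, with constants depending only on $A$, $\eps$ and $j$,
  \begin{equation}\label{e:gain}
    |\omega^{(j)}|\le Cw\lambda^j\ \text{ in }S_{T-\eps},\qquad|\omega''-\tau^2\omega+\kappa\omega^2|\le Cw\lambda^4\ \text{ in }S_{T-1-\eps}.
  \end{equation}
\end{lemma}
\begin{proof}
  Equation \eqref{e:bern} is equivalent to
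  \[
    (\CC-\alpha+\beta\partial_x^2)\av\omega=N:=\rho-\sinh\rho+\alpha\big(e^\rho\av{e^\omega-1}-\av\omega\big),
  \]
  where $N$ is at least quadratic in $\omega$. By \eqref{e:reduce}, $f=\omega+k_0^{-2}\omega''$ satisfies $\tau^2f-f''=G*N$ in $S_{T-1}$. This extends to $S_T$ because $G$ is holomorphic in $S_1$.

  Suppose that the first estimate holds up to order $j$. In slightly smaller strips we then have $|f^{(j)}|\le Cw\lambda^j$ by Cauchy's estimates, and $|(G*N)^{(j)}|\le Cw^2\lambda^j$. Hence $|f^{(j+2)}|\le Cw\lambda^{j+2}$. Since $\omega$ decays at both ends, for either choice of sign
  \[
    \omega(\zeta)=\mp\int_0^\infty(1-\cos k_0x')f'(\zeta\pm x')\,dx'.
  \]
  Differentiate $j+1$ times, choose the sign of $x$, and use \eqref{e:weights}. This gives the estimate of order $j+1$.

  The estimates with $j\le4$ show that $\tau^2f-f''$ differs from $\tau^2\omega-\omega''$, and $N$ from $\frac32\omega^2$, by $O(w\lambda^4)$. As $G$ is even, $G*N=\kappa\omega^2+O(w\lambda^4)$.
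\end{proof}

\begin{proposition}\label{p:long}
  There is a constant $L$ such that $\omega$ continues to $S_{\pi/\tau-L}$ with $|\omega|\le Cw$. The functions $\omega(\,\cdot+i\pi/\tau)$ converge locally uniformly for $\psi<-L$ to a solution $\omega_*$ of \eqref{e:gravity} with $\alpha=1$. It is real on the imaginary axis, and
  \begin{equation}\label{e:inner}
    \omega_*(\zeta)=-\tfrac43\zeta^{-2}+O(|\zeta|^{-4}).
  \end{equation}
\end{proposition}
\begin{proof}
  By \eqref{e:decay}, Lemma~\ref{l:tail} applies with $x_0=-1$ and $[t_1,t_2]=[t_0,1]$. Lemma~\ref{l:layer} then gives $|\omega|\le Aw$ in $S_{1+t_0}$ for some $A$. Let
  \[
    \omega_0=\frac{3\tau^2}{2\kappa}\sech^2\frac{\tau\zeta}2,\qquad h=\omega-\omega_0,
  \]
  and increase $A$ so that $|\omega_0|\le(A-1)w$ in $S_{\pi/\tau-1}$. Wherever the second estimate in \eqref{e:gain} holds,
  \begin{equation}\label{e:h}
    h''=(\tau^2-2\kappa\omega_0)h-\kappa h^2+O(w\lambda^4).
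  \end{equation}
  Multiplying that estimate by $\omega'$ and integrating over $(0,\infty)$, we find $h(0)=O(\tau^4)$. Also $h'(0)=0$. Fix a large $R$. Gronwall's inequality for $|x|\le R/\tau$, and the maximum principle for $|x|\ge R/\tau$, then give
  \begin{equation}\label{e:hreal}
    |h|+\tau^{-1}|h'|\le C\tau^4e^{-\tau|x|/2}\quad\text{on }\R.
  \end{equation}

  Now let $L$ be large, and suppose that $|\omega|\le Aw$ in $S_T$, where $1+t_0\le T\le\pi/\tau-L$. By Lemma~\ref{l:gain} and \eqref{e:weights}, Lemma~\ref{l:tail} applies with $x_0=-1$, $t_1=T-1-t_0/2$ and $t_2=T+7/8$. Indeed, $W\le Cw$ and $\int W\le C/L$. The continuations from the right and from the left agree with the known solution for $t<T-1$. So they fit together, and $|\omega|\le Cw$ in $S_{T+7/4}$. Hence \eqref{e:h} holds in $S_{T+1/2}$. We claim that
  \begin{equation}\label{e:hclaim}
    |h|\le Cw\lambda^2\quad\text{in }S_{T+1/2},
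  \end{equation}
  with $C$ independent of $T$ and $L$. For large $L$ this implies $|h|<w\lambda\le w$. So we may assume $|h|\le w\lambda$ while integrating along a path, and absorb $h^2$ into the error in \eqref{e:h}.

  Let $\psi\ge0$ and $Z=\zeta-i\pi/\tau$, and fix a small $\eps>0$. Where $|Z|\ge\eps/\tau$, the coefficient in \eqref{e:h} is $O(\tau^2)$, and Gronwall's inequality on vertical segments extends \eqref{e:hreal} to this region. Where $|Z|\le\eps/\tau$, the equation reads
  \[
    h''-12Z^{-2}h=O(\tau^2|h|+|Z|^{-6}),
  \]
  and the homogeneous solutions are $Z^4$ and $Z^{-3}$. We integrate inwards along a ray from $|Z|=\eps/\tau$. If $M$ is the supremum of $|Z^4h|$ on the segment traversed, then
  \[
    |h|\le C_\eps\tau|Z|^{-3}+C|Z|^{-3}\int_{|Z|}^{\eps/\tau}(\tau^2M+l^{-2})\,dl.
  \]
  Thus $M\le C_\eps+C\eps^2M$, which proves \eqref{e:hclaim}. In particular $|\omega|\le Aw$ in $S_{T+1/2}$, and induction gives the continuation. Passing to the limit in \eqref{e:hclaim} yields \eqref{e:inner}.

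  It remains to prove the symmetry. The identities \eqref{e:bern}, \eqref{e:flow} and \eqref{e:babenko} continue analytically, so the limit satisfies $(\CC-1)\eta=\eta\,\CC\eta+\frac12\CC(\eta^2)$. By \eqref{e:inner} we can write $\eta(s)=\int_0^\infty\hat\eta(k)e^{-iks}\,dk$ with $\hat\eta$ continuous. Inverting on the line $t=-1/k$ shows that $\hat\eta=\frac43k+O(k^3)$ as $k\to0$. With $c(k)=k\coth k$, the equation implies
  \[
    (c(k)-1)\im\hat\eta(k)=\int_0^k\big(c(k)+c(l)+c(k-l)\big)\re\hat\eta(k-l)\im\hat\eta(l)\,dl.
  \]
  If $M=\sup_{0<k<\eps}k^{-3}|\im\hat\eta(k)|$, this gives $M\le(\frac35+C\eps^2)M$. So $\im\hat\eta$ vanishes near $0$, and then everywhere by Gronwall's inequality. Hence $\eta$, $u=P*\eta$ and $\omega_*$ are real on the imaginary axis.
\end{proof}

\subsection{The first singularity}

We now treat both cases together. Let $\omega_*$ be given by Proposition~\ref{p:crest} in case (I) and by Proposition~\ref{p:long} in case (II). Put $t_-=0$ in case (I) and $t_-=-\infty$ in case (II). In the next proposition and its proof, all quantities refer to $\omega_*$, and $\alpha=\alpha_*$.

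Integrating \eqref{e:gravity} vertically continues $\omega_*$ to any given height for sufficiently large $|x|$, with $\omega_*=O(x^{-2})$. In case (II), \eqref{e:inner} and Vitali's theorem show that $x^2\omega_*\to-\frac43$ as $|x|\to\infty$, so that $|Q|^2\re b=1+(4+o(1))x^{-2}$. In both cases, therefore,
\begin{equation}\label{e:far}
  |Q|^2\re b>\alpha\quad\text{for large }|x|,\text{ locally uniformly in }t.
\end{equation}

\begin{proposition}\label{p:sing}
  There is a finite $t_*>t_-$ such that $\omega_*$ continues up to the height $t_*+1$, and
  \begin{equation}\label{e:nodal}
    \re Q>0\ \text{ for all }x,\qquad\im Q>0\ \text{ for }x>0,
  \end{equation}
  whenever $t_-<t<t_*$. As $s\to s_*=it_*$ from below, $Q\to0$ and $(Q^2)'\to2i\alpha/b(s_*)$, where $b(s_*)>0$.
\end{proposition}
\begin{proof}
  In case (I), \eqref{e:nodal} holds for small $t>0$. Indeed, $\im b>0$ for $x>0$, so $Q_t=\alpha(b-1/(bQ))$ has positive imaginary part wherever $Q>0$. In case (II), it holds for large negative $t$ by \eqref{e:inner}, where for $0<x\le1$ we use the symmetry and Cauchy's estimate for the remainder. Let $t_*$ be the supremum of the heights for which the first assertion holds. It is finite, since otherwise $Q$ would be a nonconstant entire function with positive real part.

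  On the line $t=t_*$ we have
  \begin{equation}\label{e:argb}
    -\pi/4<\arg b<\pi/2\quad\text{for }x\ge0.
  \end{equation}
  In case (I) with $t_*\le1$, this follows from Lemma~\ref{l:limit} and (I). Otherwise, $|\im\rho|<\pi/4$ on the line $t=t_*-1$ by \eqref{e:nodal}, and $\omega_*$ is the convolution of $\rho$ with the probability density $\frac12\sech(\pi x/2)$ on that line.

  By \eqref{e:gravity}, $Q$ and $(Q^2)'=2i\alpha(1/b-bQ)$ are bounded up to the line $t=t_*$. So $Q$ is continuous up to this line, and it continues holomorphically across it wherever $Q\ne0$. Near a zero $s_0$ we have $Q^2\sim2i\alpha(s-s_0)/b(s_0)$. As $\re b(s_0)>0$, the function $\im Q^2$ takes both signs just below $s_0$. By \eqref{e:nodal} and symmetry, the only possible zero is $s_*$. We assume that $Q(s_*)\ne0$, so that $Q(s_*)>0$, and contradict the maximality of $t_*$.

  Suppose that $\re Q=0$ at a point of the line with $x>0$. There $Q=i|Q|$ and $\partial_x\re Q=0$, and the Hopf lemma shows that $Q_t=\alpha(b-z'_+)$ is real and negative. So $z'_+-b>0$, and \eqref{e:argb} gives $-\pi/2<\arg(bz'_+)<\pi$. This contradicts $bz'_+=1/Q$. Hence $\re Q>0$ on the line, and also slightly above it.

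  On a horizontal line at or slightly above $t_*$, consider the odd function $h=\im\eta=-\im Q/2\alpha$. By \eqref{e:poisson} and \eqref{e:gravity}, $(1+\CC\eta)^2+\eta'^2=1/Q$. The imaginary part of this identity is
  \begin{equation}\label{e:im}
    (\re b-h')\,\CC h+(\re\eta')\,h'=\alpha|Q|^{-2}h.
  \end{equation}
  We have $h\not\equiv0$, for otherwise reflection would extend $Q$ to a bounded entire function. The kernel $K$ is even, positive and strictly decreasing on $(0,\infty)$. So if $h|_{(0,\infty)}$ attains a nonnegative maximum, then $\CC h>h$ at that point by \eqref{e:kernel}, and \eqref{e:im} gives
  \begin{equation}\label{e:max}
    (|Q|^2\re b-\alpha)\,h<0.
  \end{equation}
  On the line $t=t_*$ we know that $h\le0$ for $x>0$, and so \eqref{e:max} shows that $h<0$ there. If $h'(0)=0$, then \eqref{e:im} gives $(\CC h)'(0)=0$, whereas \eqref{e:kernel} gives $(\CC h)'(0)=\int K'h\,dx>0$. So $h'(0)<0$. Consequently, for any fixed $x_1$, we have $h<0$ on $(0,x_1]$ when $t$ is slightly larger than $t_*$. If $x_1$ is large, \eqref{e:far} and \eqref{e:max} give $h<0$ for $x>x_1$ as well. Thus \eqref{e:nodal} persists beyond $t_*$, and $\omega_+=-\omega_--\log Q$ continues $\omega_*$. This is the desired contradiction.
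\end{proof}

We return to the sequence, marking the quantities which belong to $\omega_*$ with a star. In case (II) we translate $\omega$, $w$ and $\lambda$ so that the point $i\pi/\tau$ becomes the origin.

\begin{proposition}\label{p:converge}
  For every $T<t_*+1$ and all large $n$, $\omega$ continues up to the height $T$, and it converges there locally uniformly to $\omega_*$.
\end{proposition}
\begin{proof}
  We first describe a single step. Let $t_-<t_1<t_2\le t_*$, and suppose that in the strip $t_1\le t\le t_2$ we have $|b'|\le Cw\lambda$ and $b\to b_*$ locally uniformly. We claim that, for small $\eps>0$, $(r,Q)$ continues from the right to
  \[
    x\ge-\eps,\qquad t_1+\eps\le t\le t_2-4\eps,
  \]
  converges there locally uniformly to $(r_*,Q_*)$, and satisfies $|\log r|+|Q-1|\le Cw$.

  Since $W\le Cw\le Cx^{-2}$, Lemma~\ref{l:tail} gives the continuation and the bound for $x\ge x_0$ and $t_1\le t\le t_2-\eps$, with $x_0$ independent of $n$. Any limit of $Q$ in this region solves the differential equation in \eqref{e:gravity}. Its difference from $Q_*$ tends to zero at $+\infty$, and solves a scalar linear homogeneous equation whose coefficient is $-i\alpha_*+O(x^{-2})$. So the difference vanishes.

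  We reach the remaining points with $x\ge\eps$ by moving horizontally to the left. A point $s$ with $|x|\le\eps$ is reached by moving horizontally to $s+2\eps(1+i)$, and then straight to $s$. By \eqref{e:nodal}, $|\arg q_*|<\pi/4$ everywhere and $\im q_*>0$ for $x>0$. Hence $\im(q_*\,ds)\le-|ds|/C$ on all these paths. As long as $(r,Q)$ is close to $(r_*,Q_*)$, the first equation in \eqref{e:y} gives $|y|\le o(1)+C\beta$, and the second gives $Q-Q_*=o(1)$ by Gronwall's inequality. This proves the claim.

  In case (I), \eqref{e:decay} allows us to apply the claim near a line $t=t_0<\min(t_*,1)$. Lemma~\ref{l:layer} and Vitali's theorem then prove the proposition, together with $|\omega|\le Cw$, for $T=1+t_0$. In case (II), Proposition~\ref{p:long} does so for $T=-L$. Suppose that both statements hold for some $T$. Then $|\omega'|\le Cw\lambda$ up to any smaller height, by Cauchy's estimates in case (I) and by Lemma~\ref{l:gain} in case (II). Apply the claim from both sides, with $t_1$ slightly below $T-1$. The two continuations agree for $t<T-1$, and so we obtain both statements for any height less than $\min(T+2,t_*+1)$. Finitely many steps complete the proof.
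\end{proof}

\subsection{The obstruction}

The last ingredient says that a Stokes constant does not vanish.

\begin{lemma}\label{l:stokes}
  Let $\pi/2<\vartheta<\pi$. The equation
  \begin{equation}\label{e:stokes}
    \frac{dp}{d\chi}=\frac{p^{-2}-1}2+\frac p{5\chi}
  \end{equation}
  has no holomorphic solution in a sector $\{|\chi|>R,\ |\arg\chi|\le\vartheta\}$ which tends to $1$ at infinity.
\end{lemma}
\begin{proof}
  Write the equation as $p'=-(p-1)+f(p,\chi)$, where $f=O(|p-1|^2+|\chi|^{-1})$. For $\re\chi<0$ and large $|\chi|$, the contraction principle gives a holomorphic solution $p_0=1+O(1/\chi)$ of
  \[
    p_0(\chi)=1+\int_0^\infty e^{-l}f\big(p_0(\chi-l),\chi-l\big)\,dl,
  \]
  and hence of \eqref{e:stokes}. If $p$ were a solution as in the statement, then $(p-p_0)'=(-1+o(1))(p-p_0)$ as $|\chi|\to\infty$ on the rays $\arg\chi=\pm\vartheta$. The difference would grow exponentially unless it vanished. So $p$ and $p_0$ fit together to a single-valued bounded function near infinity, with a convergent expansion $p=\sum_{j\ge0}c_j\chi^{-j}$ and $c_0=1$. By \eqref{e:stokes},
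  \[
    p=\Big(1-\sum_{j\ge0}(2j+\tfrac25)c_j\chi^{-j-1}\Big)^{-1/2}.
  \]
  All Taylor coefficients of $(1-x)^{-1/2}$ are positive, and so by induction $c_{j+1}\ge(j+\frac15)c_j>0$. The series therefore diverges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  By Proposition~\ref{p:converge}, $b\to b_*$ in a full neighbourhood of $s_*$. Put $b_0=b_*(s_*)>0$ and fix a small $\eps>0$. By Proposition~\ref{p:sing}, $Q_*$ maps a half-disc below $s_*$ conformally onto a domain containing the arc
  \[
    \Gamma=\{|Q|=\eps,\ |\arg Q|\le6\pi/25\}.
  \]
  By Proposition~\ref{p:converge}, for large $n$ we can use $Q$ as the independent variable near $\Gamma$. Set
  \[
    p=\frac{Q^{1/2}}q,\qquad\chi=\frac{2b_0}{5\alpha\beta}\,Q^{5/2}.
  \]
  Then $\Gamma$ becomes the arc $|\chi|=R_n$, $|\arg\chi|\le3\pi/5$, where $R_n\to\infty$. On it, $p\to1$ and $|s-s_*|\le C\eps^2$. The system \eqref{e:ode} turns into a system for $(s,p)$:
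  \begin{equation}\label{e:final}
    \frac{ds}{dQ}=\frac{bq^2}{i\alpha(1-b^2q^2)},\qquad\frac{dp}{d\chi}=\mu\,\frac{p^{-2}-1}2+\tilde\mu\,\frac p{5\chi},
  \end{equation}
  where $b=b(s)$ and
  \[
    \mu=\frac b{b_0(1-b^2q^2)},\qquad\tilde\mu=1+2Q\,\frac{b'}b\frac{ds}{dQ}.
  \]
  As long as $p$ is near $1$ and $s$ is near $s_*$, we have $|ds/dQ|\le C|Q|$ and $\tilde\mu=1+O(|Q|^2)$.

  Fix a large $R$. To reach a point $\chi$ with $R\le|\chi|\le R_n$ and $0\le\pm\arg\chi\le3\pi/5$, start at the endpoint $R_ne^{\pm3\pi i/5}$ of the arc, move radially to $|\chi|e^{\pm3\pi i/5}$, and then follow the chord to $\chi$. On this path $\re d\chi\ge\frac3{10}|d\chi|$, and the distance from the origin is at least $|\chi|/2$. Its image in the $Q$-plane has length $O(\eps)$. As long as $p$ is near $1$, therefore, $|s-s_*|\le C\eps^2$ and $|\mu-1|\le C\eps$. In terms of arclength $l$,
  \[
    \frac{d}{dl}|p-1|\le-\frac15|p-1|+\frac C{|\chi|}.
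  \]
  It follows that the solution exists along the whole path, and that
  \begin{equation}\label{e:pbound}
    |p-1|\le o(1)+C/|\chi|.
  \end{equation}
  We obtain holomorphic solutions of \eqref{e:final} in the upper and lower halves of the sector. By analytic continuation along $\Gamma$, both agree with the given solution at $\chi=R_n$. Hence they coincide on the real axis, and define a single solution in the whole sector.

  Now let $n\to\infty$ with $\chi$ in a compact set. Then $Q\to0$ and $ds/d\chi\to0$. So $\tilde\mu\to1$, and $\mu$ converges to a constant $\mu_0=1+O(\eps)$. By \eqref{e:pbound} and Montel's theorem, $p$ converges to a holomorphic function $1+O(1/\chi)$ in $\{|\chi|>R,\ |\arg\chi|<3\pi/5\}$. As a function of $\mu_0\chi$, the limit solves \eqref{e:stokes}. For small $\eps$ this contradicts Lemma~\ref{l:stokes}, and the theorem is proved.
\end{proof}

\end{document}
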